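# Global dissipative solutions of the Euler and ideal MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every divergence-free datum in $L^2$ gives rise to a global weak solution of the incompressible Euler equations whose energy is non-increasing on all of $[0,\infty)$. This holds in every dimension $d\ge2$, on the torus and in arbitrary domains, and also for the 3D ideal MHD equations. The proof rests on a dichotomy. Up to a critical time, all admissible solutions, including measure-valued ones, coincide with one conservative weak solution. After that time, a whole channel of decreasing energy profiles is realized by weak solutions. For the periodic Euler equations, these can be chosen to satisfy the local energy inequality after the critical time.

## 1. Introduction and main results

This paper concerns the Cauchy problem for the incompressible Euler equations
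$$\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1.1}$$
The domain $\Omega$ is $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ or any nonempty open subset of $\mathbb R^d$, with $d\ge2$. Let $L^2_\sigma$ be the $L^2$ closure of the smooth, compactly supported, divergence-free fields. Weak solutions are weakly continuous in time with values in $L^2_\sigma$, and satisfy (1.1) against such fields (Definition 2.1).

With positive viscosity, Leray's theorem [21] provides a global weak solution with an energy inequality for every $u_0\in L^2_\sigma$. The corresponding problem for (1.1) is to find a global weak solution which is *admissible*, that is,
$$\|u(t)\|_{L^2}\le\|u_0\|_{L^2}\qquad\text{for all }t\ge0. \tag{1.2}$$
The measure-valued solutions of DiPerna and Majda [12] and the generalized solutions of Lions [22] exist for all data, but need not solve (1.1). Wiedemann [27] constructed weak solutions for all periodic data, but their energy jumps upward at $t=0$. Székelyhidi and Wiedemann [26] obtained (1.2) for a dense set of data. To our knowledge, the existence of global admissible solutions has remained open, even for smooth data in three dimensions and for $L^2$ data in two; see the survey [28].

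For the Navier–Stokes and viscous MHD equations, Cheskidov, Zeng and Zhang [6] constructed infinitely many weak solutions with continuous decreasing energy from each $H^{1/2}$ datum. They point out that weak–strong uniqueness rules out such a theorem at zero viscosity. We show that global solutions with non-increasing energy nevertheless exist at zero viscosity, for all $L^2$ data, and we characterize when they fail to be unique.

**Definition 1.1 (Dissipative solution).** A global weak solution is *dissipative* if $\|u(t)\|_{L^2}\le\|u(s)\|_{L^2}$ for all $0\le s\le t$.

No exceptional times $s$ are allowed, so a dissipative solution is right-continuous in $L^2$. This is the strong energy inequality of [10]. Continuity of the energy, which is also required in [6], is discussed in Remark 1.7.

**Theorem 1.2 (Dissipative solutions to Euler).** *For every $u_0\in L^2_\sigma(\Omega)$, problem (1.1) has a dissipative solution on $[0,\infty)$. Either there is a continuum of such solutions, or there is exactly one and its energy is constant on a right neighborhood of every time.*

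The argument also covers the ideal MHD system
$$\begin{cases}\partial_tu+(u\cdot\nabla)u-(B\cdot\nabla)B+\nabla P=0,\\ \partial_tB+(u\cdot\nabla)B-(B\cdot\nabla)u=0,\\ \operatorname{div}u=\operatorname{div}B=0.\end{cases} \tag{1.3}$$
Here admissible and dissipative solutions are defined through the energy $\|u\|_{L^2}^2+\|B\|_{L^2}^2$.

**Theorem 1.3 (Dissipative solutions to ideal MHD).** *Let $\Omega=\mathbb T^3$ or $\mathbb R^3$. The conclusions of Theorem 1.2 hold for (1.3) and every $(u_0,B_0)\in L^2_\sigma\times L^2_\sigma$.*

Both theorems follow from a description of the whole Cauchy problem. Write $z$ for the unknown of either system and $\|z\|^2$ for its energy. In Section 2 we attach to each datum $z_0$ a nonempty convex set $\mathcal A(z_0)$ of *relaxed solutions*. It contains all admissible weak solutions and, for (1.1), the barycenters of all admissible measure-valued solutions.

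**Theorem 1.4.** *In the setting of Theorem 1.2 or 1.3, let $z_0$ be any datum and $E_0=\|z_0\|^2$. There is a critical time $T_*=T_*(z_0)\in[0,\infty]$ with the following properties.*

*(i) Rigid phase: there is a weak solution $z_*\in C([0,T_*);L^2)$ of constant energy $E_0$, and every element of $\mathcal A(z_0)$ equals $z_*$ on $[0,T_*)$.*

*(ii) Flexible phase: if $T_*<\infty$, there is a continuous, strictly decreasing function $\underline e$ on $[T_*,\infty)$, smooth for $t>T_*$ and with $\underline e(T_*)=E_0$, such that the following holds. For every bounded continuous function $e>\underline e$ on $(T_*,\infty)$, there is a global weak solution $z$ with datum $z_0$ and*
$$z=z_*\ \text{ on }[0,T_*),\qquad z\in C((T_*,\infty);L^2),\qquad \|z(t)\|^2=e(t)\ \text{ for all }t>T_*.$$

*(iii) Density: every element of $\mathcal A(z_0)$ is a weak $L^2$ limit, uniformly in time, of weak solutions with the same datum $z_0$ and with energy $E_0$ at all times $t\ne T_*$.*

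In particular, every datum has a global weak solution which conserves energy at all times except possibly one.

In the flexible phase, the energy balance can be made local in the sense of Duchon and Robert [13].

**Theorem 1.5 (Local energy balance).** *Consider (1.1) on $\mathbb T^d$, with $T_*<\infty$. If $e$ is smooth, the solution in Theorem 1.4(ii) can be chosen so that $u\in C((T_*,\infty);L^3)$, the pressure is continuous for $t>T_*$, and*
$$\partial_t\frac{|u|^2}2+\operatorname{div}\Big[\Big(\frac{|u|^2}2+p\Big)u\Big]=\frac12e'(t)\qquad\text{in }\mathcal D'((T_*,\infty)\times\mathbb T^d). \tag{1.4}$$
*The same holds in Theorem 1.4(iii), with $e\equiv E_0$.*

**Remark 1.6.** By (i) and (ii), $T_*$ is exactly the maximal time of uniqueness among admissible weak solutions. Uniqueness in this class therefore implies both conservation of energy and uniqueness among relaxed solutions. For smooth periodic data, $T_*$ is at least the classical lifespan, by weak–strong uniqueness [5, 22]. For the flat vortex sheet, $T_*=0$ by [25].

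**Remark 1.7.** Let $T_*<\infty$. All admissible solutions take the same value at $T_*$, by weak continuity. If that value has energy $E_0$, then (ii) gives a continuum of solutions in $C([0,\infty);L^2)$ whose energy decreases strictly after $T_*$. Otherwise the energy of every admissible solution is discontinuous at $T_*$. We do not know whether the second case occurs.

**Remark 1.8.** Let $u^\nu$ be Navier–Stokes solutions satisfying (1.2), for instance those of Leray or those of [6], with $u^\nu(0)\to u_0$ in $L^2$ as $\nu\to0$. The proof of Lemma 2.3(d) shows that their weak limits lie in $\mathcal A(u_0)$. Hence $u^\nu(t)$ converges strongly for every $t<T_*$. Any failure of strong convergence, or any anomalous loss of energy in finite time, forces (1.1) to have infinitely many admissible solutions.

**Remark 1.9.** We do not claim that the solutions in the flexible phase are limits of Leray–Hopf solutions, that they conserve magnetic helicity, or that (1.4) holds across $t=T_*$. Our method also does not settle the question, recalled in [6], of Leray–Hopf solutions without exceptional times at fixed positive viscosity.

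### 1.1. Review of related literature

**1.1.1. Convex integration for the Euler equations.** De Lellis and Székelyhidi [9, 10] showed that a continuous strict subsolution yields weak solutions with prescribed energy. Admissible solutions were then obtained for special classes of data, including vortex sheets [23, 25] and dense sets of $L^2$ or Hölder data [7, 26]. The closest result to Theorem 1.4(iii) is [26], where admissible measure-valued solutions are approximated by admissible weak solutions whose initial data are also perturbed. Flows satisfying the local energy inequality were constructed for special data in [8, 10, 18, 19].

**1.1.2. Continuation past singularities.** Compactness gives global solutions under structural assumptions, as in Delort's theorem [11] or the axisymmetric theory of [2]. Classical 3D solutions can break down, from $C^{1,\alpha}$ data [15] and, according to [1], from smooth periodic data. Theorem 1.2 provides a dissipative continuation of any such finite-energy solution.

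**1.1.3. Ideal MHD.** Bounded wild solutions were constructed by Faraco, Lindberg and Székelyhidi [16]. Our building blocks are the intermittent shear flows of Beekie, Buckmaster and Vicol [3]. We localize them and keep track of their exact energy cost.

**1.1.4. Generalized solutions.** Our relaxed solutions are a version of the energy-variational solutions of Lasarzik [20] and Eiter and Lasarzik [14], which form convex sets. Restarting a generalized solution to remove an energy defect is a standard device in selection theory [4, 17]. The new step here is to average countably many restarts, which produces a strict subsolution with the original datum.

### 1.2. Restarting, averaging and the energy channel

A weak limit of approximate solutions solves the equations up to a stress. Realizing that stress by convex integration may cost all the energy lost in the limit, and the scheme also needs a positive margin. At first sight, (1.2) leaves no room for this margin.

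If no relaxed solution ever loses energy, the stress vanishes and there is nothing to realize. Suppose instead that one of them has lost an amount $d_n>0$ at time $t_n$. Restarting it at $t_n$ frees the energy $d_n$ for all later times. Such times may accumulate at $T_*$, so there need not be a first restart. We therefore average all the restarted solutions with weights $2^{-n}$. By convexity, the average has the margin
$$\sum_{n:\,t_n<t}2^{-n}d_n>0\qquad\text{for every }t>T_*.$$

We have no rate for this margin, and no regularity beyond $L^2$. The remaining steps are arranged so that each loses less than any prescribed positive continuous function of time.

**Notations.** We write $(\nabla v)_{ij}=\partial_jv_i$ and $(\operatorname{div}M)_i=\partial_jM_{ij}$. The trace-free part of a matrix $M$ is $M^\circ$, and $|M|$ is its Euclidean norm. The mean of a periodic function $h$ is $\overline h$, and $t\wedge1=\min\{t,1\}$. Balls in $\mathbb T^d$ are taken small enough to be identified with Euclidean balls.

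## 2. Relaxation and the convex integration scheme

In the Elsässer variables $z^\pm=u\pm B$, system (1.3) reads
$$\partial_tz^\pm+(z^\mp\cdot\nabla)z^\pm+\nabla P=0,\qquad\operatorname{div}z^\pm=0. \tag{2.1}$$
The Euler equations are the case $z^+=z^-$. We treat the two systems together with the following conventions.

- For MHD, $V=\mathbb R^3\times\mathbb R^3$, and $\mathbb M$ is the space of trace-free matrices.
- For Euler, $V=\{(a^+,a^-)\in\mathbb R^d\times\mathbb R^d:a^+=a^-\}$, and $\mathbb M$ is the space of symmetric trace-free matrices.

Give $V$ the inner product $\frac12(a^+\cdot b^++a^-\cdot b^-)$. Let $\mathscr V$ be the space of fields in $C_c^\infty(\Omega;V)$ with both components divergence free. Let $\mathcal H$ be its $L^2$ closure, with inner product $\langle\cdot,\cdot\rangle$. Then $\|z\|^2$ is the energy. Set
$$Q(a)=(a^+\otimes a^-)^\circ,\qquad D\varphi=\tfrac12\big(\nabla\varphi^++(\nabla\varphi^-)^T\big). \tag{2.2}$$

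**Definition 2.1.** A weak solution on a time interval is a weakly continuous $\mathcal H$-valued function $z$ such that, for all $s<t$ in that interval and all $\varphi\in\mathscr V$,
$$\langle z(t)-z(s),\varphi\rangle=\int_s^t\!\!\int_\Omega D\varphi:Q(z). \tag{2.3}$$

This is the usual distributional formulation with divergence-free test functions. We will often use the identity
$$\langle\Delta\Phi,\varphi\rangle=-2\int_\Omega D\Phi:D\varphi,\qquad\varphi\in\mathscr V. \tag{2.4}$$
It holds for any $V$-valued distribution $\Phi$, because the cross terms vanish after an integration by parts.

### 2.1. Initialization: relaxed solutions

For $R,A\in\mathbb M$, define the energy cost of a stress and its dual by
$$\gamma(R)=\inf\Big\{\sum_k|a_k|^2:\ R=\sum_kQ(a_k),\ a_k\in V\Big\},\qquad\kappa(A)=\max_{a\in V,\,|a|=1}A:Q(a), \tag{2.5}$$
where the sums are finite.

We have $\gamma(R)\le C_d|R|$. For MHD this follows by decomposing $R$ into its entries, and for Euler by diagonalizing $R+|R|\,\mathrm{Id}\ge0$. Thus $\gamma$ is finite and sublinear, hence Lipschitz.

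If $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis, then $\sum_lQ((\mathbf e_l,\mathbf e_l))=0$. Together with $|Q(a)|\le|a|^2$, this gives $0\le\kappa(A)\le|A|$. Since a sublinear function is the maximum of the linear functions below it,
$$\gamma(R)=\max_{A\in K}A:R,\qquad K:=\{A\in\mathbb M:\kappa(A)\le1\}. \tag{2.6}$$
For $\varphi\in\mathscr V$, put $\kappa_\varphi=\sup_x\kappa(D\varphi(x))$.

Fix nonzero fields $\varphi_n$, $n\ge1$, which are dense in $\mathscr V$ for the norm $[\varphi]=\|\varphi\|+\|D\varphi\|_{L^\infty}$. Define
$$\|v\|_w=\sum_n2^{-n}\frac{|\langle v,\varphi_n\rangle|}{[\varphi_n]},\qquad f_*=\sum_n2^{-n}\frac{|\varphi_n|}{[\varphi_n]}. \tag{2.7}$$
Then $\|v\|_w\le\int f_*|v|\le\|v\|$, and $\|\cdot\|_w$ metrizes weak convergence on bounded subsets of $\mathcal H$.

**Definition 2.2.** Let $b$ be a bounded Borel function of time. A weakly continuous $\mathcal H$-valued function $z$ is a *relaxed solution with budget $b$* if $\|z(t)\|^2\le b(t)$ for all $t$, and
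$$\langle z(t)-z(s),\varphi\rangle-\int_s^t\!\!\int_\Omega D\varphi:Q(z)\le\kappa_\varphi\int_s^t\big(b-\|z\|^2\big) \tag{2.8}$$
for all $s<t$ and $\varphi\in\mathscr V$. We denote by $\mathcal A(z_0)$ the set of relaxed solutions on $[0,\infty)$ with $z(0)=z_0$ and constant budget $\|z_0\|^2$.

The barycenter of an admissible measure-valued Euler solution satisfies (2.8). Indeed, its stress is a positive semidefinite measure whose trace has mass at most $\|u_0\|^2-\|u(t)\|^2$.

The quadratic form $q_\varphi(z)=\kappa_\varphi\|z\|^2-\int D\varphi:Q(z)$ is continuous and nonnegative on $\mathcal H$. It is therefore convex and weakly lower semicontinuous. In terms of it, (2.8) becomes
$$\langle z(t)-z(s),\varphi\rangle+\int_s^tq_\varphi(z)\le\kappa_\varphi\int_s^tb. \tag{2.9}$$
Applying this to $\pm\varphi_n$ gives
$$\|z(t)-z(s)\|_w\le|t-s|\sup b. \tag{2.10}$$

**Lemma 2.3.**

*(a) A weak solution with $\|z\|^2\le b$ is a relaxed solution with budget $b$. A relaxed solution is a weak solution on any interval where $\|z\|^2=b$.*

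*(b) Budgets may be increased. Relaxed solutions on adjacent intervals which agree at the common endpoint may be concatenated.*

*(c) A countable convex combination of relaxed solutions with uniformly bounded budgets is a relaxed solution. Its budget is the same combination of the budgets.*

*(d) The set $\mathcal A(z_0)$ is nonempty for every $z_0\in\mathcal H$.*

*Proof.* Part (a) follows from (2.8) applied to $\pm\varphi$. Parts (b) and (c) follow from (2.9) and the convexity of $q_\varphi$ and $\|\cdot\|^2$.

For (d), let $z_N$ be the Galerkin solution of (2.3) in $X_N=\operatorname{span}(\varphi_1,\dots,\varphi_N)$, starting from the orthogonal projection of $z_0$. Since $\int Dz_N:Q(z_N)=0$, it is global and $\|z_N(t)\|\le\|z_0\|$. It satisfies (2.9) for $\varphi\in X_N$, with $b=\|z_0\|^2$.

For each $n$, the functions $\langle z_N,\varphi_n\rangle$ with $N\ge n$ are equi-Lipschitz. Hence a subsequence converges weakly at every time to a weakly continuous function $z$ with $z(0)=z_0$. Lower semicontinuity and Fatou's lemma give $\|z\|^2\le b$, and (2.9) for each $\varphi_n$. All terms of (2.9) are continuous in $\varphi$ for the norm $[\,\cdot\,]$, so $z\in\mathcal A(z_0)$. $\square$

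### 2.2. Selection of the critical time and the energy profile

Fix $z_0$, let $E_0=\|z_0\|^2$, and define
$$T_*=\inf\{t\ge0:\ \|z(t)\|^2<E_0\text{ for some }z\in\mathcal A(z_0)\}, \tag{2.11}$$
with $\inf\emptyset=\infty$.

**Lemma 2.4 (Rigidity).** *All elements of $\mathcal A(z_0)$ coincide on $[0,T_*)$ with a weak solution $z_*\in C([0,T_*);\mathcal H)$ of energy $E_0$.*

*Proof.* Let $z,z'\in\mathcal A(z_0)$ and $t<T_*$. Their midpoint also belongs to $\mathcal A(z_0)$, so all three have energy $E_0$ at time $t$. The parallelogram identity gives $z(t)=z'(t)$. The common value is a weak solution by Lemma 2.3(a). It is strongly continuous because it is weakly continuous with constant norm. $\square$

**Proposition 2.5 (Energy margin).** *Suppose $T_*<\infty$. There are $y\in\mathcal A(z_0)$ and a continuous, strictly decreasing function $\underline e$ on $[T_*,\infty)$, smooth for $t>T_*$ and with $\underline e(T_*)=E_0$, such that $y$ is a relaxed solution with budget $\underline e$ on $[T_*,\infty)$.*

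*Proof.* By (2.11), there are times $t_n\ge T_*$ with $t_n\to T_*$, not necessarily distinct, and $z_n\in\mathcal A(z_0)$ such that
$$d_n:=E_0-\|z_n(t_n)\|^2>0.$$
Let $y_n$ equal $z_n$ on $[0,t_n]$, and continue it by a time translate of an element of $\mathcal A(z_n(t_n))$. Then $y_n$ is a relaxed solution with budget $E_0-d_n\mathbf 1_{(t_n,\infty)}$.

By Lemma 2.3(c), $y=\sum_{n\ge1}2^{-n}y_n$ is a relaxed solution with datum $z_0$ and budget $E_0-m$, where
$$m(t)=\sum_{n:\,t_n<t}2^{-n}d_n.$$
The function $m$ is non-decreasing, and positive on $(T_*,\infty)$. We can therefore choose a smooth function $g$ on $(T_*,\infty)$ with $0<g(s)\le m(s)\exp(T_*-s)$. Then $\int_{T_*}^tg\le m(t)$, and $\underline e(t)=E_0-\int_{T_*}^tg$ has the required properties. $\square$

### 2.3. Main iterative estimates

From here until Section 6, time is translated so that the flexible phase is $(0,\infty)$.

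**Definition 2.6.** A *subsolution* is a pair $(z,R)\in C((0,\infty);\mathcal H\times L^1(\Omega;\mathbb M))$ such that
$$\frac d{dt}\langle z,\varphi\rangle=\int_\Omega D\varphi:\big(Q(z)+R\big)\qquad\text{for all }\varphi\in\mathscr V. \tag{2.12}$$
Its total energy is the continuous function $\mathcal E(z,R)=\|z\|^2+\int_\Omega\gamma(R)$.

The symmetric and skew-symmetric parts of $R$ are the Reynolds and magnetic stresses.

**Proposition 2.7 (Initial subsolution).** *Let $y$ be a relaxed solution on $[0,\infty)$ with a continuous non-increasing budget $b$. Let $e>b$ be continuous on $(0,\infty)$, and let $\varepsilon>0$. Then there is a subsolution such that, for all $t>0$,*
$$\mathcal E(z,R)(t)<e(t),\qquad\|z(t)-y(t)\|_w\le\varepsilon\,(t\wedge1).$$

**Proposition 2.8 (Main iteration).** *Let $e$ and $\eta>0$ be continuous on $(0,\infty)$, and let $(z,R)$ be a subsolution with $\mathcal E(z,R)<e$. Then there is a subsolution $(z',R')$ such that, at every positive time,*
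$$\|R'\|_{L^1}\le\eta,\quad\|z'-z\|_w\le\eta,\quad\big|\|z'\|^2-e\big|\le\eta,\quad\|z'-z\|^2\le e-\|z\|^2+\eta. \tag{2.13}$$

**Proposition 2.9 (Local balance).** *Consider the Euler equations on $\mathbb T^d$. Let $(z,R)$ be a subsolution with $\mathcal E(z,R)<e$, where $e$ is smooth on $(0,\infty)$, and let $\varepsilon>0$. Then there is a weak solution $u\in C((0,\infty);L^3)$ with continuous pressure which satisfies (1.4) on $(0,\infty)\times\mathbb T^d$, and*
$$\|u(t)\|^2=e(t),\qquad\|u(t)-z(t)\|_w\le\varepsilon\,(t\wedge1)\qquad\text{for all }t>0.$$

These three propositions are proved in Sections 3, 4 and 5, respectively.

## 3. Reynolds and magnetic stresses

By duality, (2.8) produces a stress which is only a measure. The next lemma, proved in the Appendix, replaces it by an integrable stress at almost the same cost.

**Lemma 3.1.** *Let $v\in\mathcal H$, $N\in L^1(\Omega;\mathbb M)$ and $m\ge0$ satisfy*
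$$\langle v,\varphi\rangle-\int D\varphi:N\le m\,\kappa_\varphi\qquad\text{for all }\varphi\in\mathscr V.$$
*For every $\delta>0$ there is $R\in L^1(\Omega;\mathbb M)$ such that $\int\gamma(R)\le m+\delta$ and*
$$\langle v,\varphi\rangle=\int D\varphi:(N+R)\qquad\text{for all }\varphi\in\mathscr V.$$

*Proof of Proposition 2.7.*

**Step 1: Averaging in time.** Define $\tau$ by $\tau(0)=0$ and
$$\tau'(t)=\frac{\min\{e(t)-b(t),\ \varepsilon\exp(-t)\}}{2(1+b(0))}>0.$$
For $t>0$, set
$$\bar y(t)=\int_0^1y(t+\theta\tau(t))\,d\theta=\frac1{\tau(t)}\int_t^{t+\tau(t)}y(s)\,ds.$$
The second expression shows that $\bar y\in C((0,\infty);\mathcal H)$. Since $b$ is non-increasing, $\|\bar y\|^2\le b$. By (2.10),
$$\|\bar y(t)-y(t)\|_w\le b(0)\tau(t)\le\tfrac\varepsilon2(t\wedge1). \tag{3.1}$$

Apply (2.9) on $[s+\theta\tau(s),\,t+\theta\tau(t)]$ and change variables. The Jacobian $1+\theta\tau'$ lies between $1$ and $1+\tau'$. As $q_\varphi\ge0$ and $b$ is non-increasing, we obtain
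$$\big\langle y(t+\theta\tau(t))-y(s+\theta\tau(s)),\varphi\big\rangle+\int_s^tq_\varphi\big(y(r+\theta\tau(r))\big)\,dr\le\kappa_\varphi\int_s^t(1+\tau')\,b.$$
Integrate in $\theta$ and use Jensen's inequality. This shows that $\bar y$ is a relaxed solution on $(0,\infty)$ with the continuous budget $\bar b=(1+\tau')b<e$.

**Step 2: Stresses on a time grid.** Let $\delta$ be a continuous function on $(0,\infty)$ with values in $(0,1]$, to be fixed below. Choose an increasing sequence $(t_i)_{i\in\mathbb Z}$ with limits $0$ and $\infty$, and put
$$J_i=[t_{i-1},t_{i+2}],\qquad\delta_i=\min_{J_i}\delta.$$
By uniform continuity on compact intervals, we can take the grid so fine that $\bar y$ and $\bar b$ oscillate by at most $\delta_i$ on $J_i$.

Let $N_i$ and $m_i$ be the averages over $[t_i,t_{i+1}]$ of $Q(\bar y)$ and of $\bar b-\|\bar y\|^2$, and let
$$v_i=\frac{\bar y(t_{i+1})-\bar y(t_i)}{t_{i+1}-t_i}.$$
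By (2.8), Lemma 3.1 applies to $(v_i,N_i,m_i)$. It gives $R_i\in L^1$ with
$$\langle v_i,\varphi\rangle=\int D\varphi:(N_i+R_i),\qquad\int\gamma(R_i)\le m_i+\delta_i. \tag{3.2}$$

**Step 3: Interpolation.** Let $L$ be the piecewise affine interpolant of the values $\bar y(t_i)$. We round off its corners.

Put $h_i=\frac13\min\{t_i-t_{i-1},\,t_{i+1}-t_i\}$. Let $\chi_i$ be the continuous function which equals $1$ on $[t_i+h_i,\,t_{i+1}-h_{i+1}]$, vanishes outside $[t_i-h_i,\,t_{i+1}+h_{i+1}]$, and is affine in between. Then $\sum_i\chi_i=1$.

The function $\sum_i\chi_iv_i-\partial_tL$ is supported in the intervals $[t_i-h_i,t_i+h_i]$, and by symmetry has zero integral over each of them. Hence there is $z\in C^1((0,\infty);\mathcal H)$ with $\partial_tz=\sum_i\chi_iv_i$ which equals $L$ outside these intervals. On the $i$-th interval, $\|z-L\|\le h_i\|v_i-v_{i-1}\|$. Therefore
$$\|z(t)-\bar y(t)\|\le3\delta_i\le3\delta(t)\qquad\text{for }t\in\operatorname{supp}\chi_i. \tag{3.3}$$

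Set $R=\sum_i\chi_i(N_i+R_i)-Q(z)$. By (3.2), $(z,R)$ is a subsolution. On $\operatorname{supp}\chi_i$,
$$\|N_i-Q(z)\|_{L^1}+\big|m_i-(\bar b-\|z\|^2)\big|\le C\delta,$$
where $C$ depends only on $b(0)$. Sublinearity of $\gamma$ now gives $\mathcal E(z,R)\le\bar b+C'\delta$, with $C'$ depending only on $b(0)$ and $d$.

It remains to take $\delta$ with $C'\delta<e-\bar b$ and $3\delta\le\frac\varepsilon2(t\wedge1)$, and to combine (3.1) with (3.3). $\square$

## 4. Velocity and magnetic flows

### 4.1. Intermittent building blocks

Let $h_1\in C_c^\infty(0,1)$ satisfy $\int h_1=0$ and $\int h_1^2=1$. For $0<\theta\le1$, let $h$ be the $1$-periodic extension of $\theta^{-1/2}h_1(s/\theta)$, $s\in[0,1]$. Then
$$\overline h=0,\qquad\overline{h^2}=1,\qquad\overline{|h|}\le\theta^{1/2},\qquad\overline{h^3}=\theta^{-1/2}\!\int h_1^3. \tag{4.1}$$
Choose periodic functions $H$ and $G$ with $H''=h$ and $G''=h^2-1$.

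For a unit vector $\xi$ and a vector $a\perp\xi$ in $\mathbb R^d$, define
$$X_a=a\,(\xi\cdot\nabla)-\xi\,(a\cdot\nabla).$$
The field $X_a\psi$ is divergence free for every scalar function $\psi$.

**Lemma 4.1.** *Let $a\in V$, let $\alpha\in C_c^\infty((0,\infty)\times U)$ for a ball $U\subset\Omega$, let $0\le f\in C((0,\infty);L^2)$, and let $\varepsilon>0$. There are smooth fields $w$ and $S$, supported in $\operatorname{supp}\alpha$, with $w(t)\in\mathscr V$ and $S$ valued in $\mathbb M$, such that*
$$\frac d{dt}\langle w,\varphi\rangle=\int D\varphi:\big(Q(w)-\alpha^2Q(a)+S\big)\qquad\text{for all }\varphi\in\mathscr V, \tag{4.2}$$
*and, at all times,*
$$\|S\|_{L^1}+\int f|w|+\Big|\|w\|^2-|a|^2\!\int\alpha^2\Big|\le\varepsilon. \tag{4.3}$$

*Proof.* Choose a unit vector $\xi$ orthogonal to $a^+$ and $a^-$. This is possible because either $a^+=a^-$ or $d=3$. With $\phi=\lambda\xi\cdot x$, define
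$$\Phi=\lambda^{-2}\alpha H(\phi)\,a,\qquad w^\pm=\Delta\Phi^\pm-\nabla\operatorname{div}\Phi^\pm,\qquad T=(X_{a^+}\otimes X_{a^-})\big[\lambda^{-2}\alpha^2G(\phi)\big]. \tag{4.4}$$
Then $\operatorname{div}w^\pm=0$ and $\operatorname{div}T=\operatorname{div}T^T=0$. In the Euler case, $T$ is symmetric.

Since $a^\pm\cdot\nabla\phi=0$, we have, uniformly as $\lambda\to\infty$,
$$w=\alpha h(\phi)a+O(\lambda^{-1}),\qquad T=\alpha^2\big(h(\phi)^2-1\big)\,a^+\otimes a^-+O(\lambda^{-1}). \tag{4.5}$$
By (2.4), equation (4.2) holds with
$$S=(T-2D\partial_t\Phi)^\circ-Q(w)+\alpha^2Q(a),$$
and (4.5) shows that $S=O(\lambda^{-1})$.

The families $\{\alpha(t)^2\}$ and $\{f(t)|\alpha(t)|\}$ are compact in $L^1$. By the Riemann–Lebesgue lemma, uniformly in $t$,
$$\|w\|^2\to|a|^2\!\int\alpha^2,\qquad\int f|w|\to\overline{|h|}\,|a|\int f|\alpha|.$$
To obtain (4.3), choose first $\theta$ small and then $\lambda$ large. $\square$

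### 4.2. Verification of the iterative estimates

*Proof of Proposition 2.8.*

**Step 1: The amplitudes.** Put $g=e-\|z\|^2$, so that $\int\gamma(R)<g$. Fix a time $s$. Approximate $R(s)$ in $L^1$ by a finite sum $\sum_l\beta_l^2R_l$, where $R_l\in\mathbb M$ and the $\beta_l\in C_c^\infty(\Omega)$ have disjoint supports, each contained in a ball in $\Omega$. Since $\gamma$ is Lipschitz, a close enough approximation satisfies
$$\sum_l\gamma(R_l)\int\beta_l^2<g(s).$$

Decompose each $R_l$ almost optimally in (2.5). Then add the $d$ vectors $(\mathbf e_l,\mathbf e_l)$ with a common amplitude, which supplies any missing energy and no stress. After relabeling, we have a finite family with
$$\Big\|R(s)-\sum_k\beta_k^2Q(a_k)\Big\|_{L^1}<\frac{\eta(s)}4,\qquad\sum_k|a_k|^2\!\int\beta_k^2=g(s).$$

By continuity, the same family approximates $R(t)$ and $g(t)$ to within $\eta(t)/4$ for $t$ near $s$. Take a locally finite partition $\sum_i\chi_i(t)^2=1$, with $\chi_i\in C_c^\infty(0,\infty)$ subordinate to these neighborhoods. Multiply each family by its cutoff $\chi_i$ and enumerate the result as $(\alpha_k,a_k)_{k\ge1}$. The time supports $I_k$ of the $\alpha_k$ are compact and locally finite, and at all times
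$$\Big\|R-\sum_k\alpha_k^2Q(a_k)\Big\|_{L^1}\le\frac\eta4,\qquad\Big|g-\sum_k|a_k|^2\!\int\alpha_k^2\Big|\le\frac\eta4. \tag{4.6}$$

**Step 2: The perturbations.** Let $z^{(0)}=z$. Given $z^{(k-1)}$, apply Lemma 4.1 to $(\alpha_k,a_k)$ with
$$f=f_*+|z|+|z^{(k-1)}|,\qquad\varepsilon_k=2^{-k-3}\min_{I_k}\eta.$$
This gives $w_k$ and $S_k$, and we set $z^{(k)}=z^{(k-1)}+w_k$. At each time $t$, the $\varepsilon_k$ with $t\in I_k$ sum to at most $\eta(t)/8$.

The interaction term $C_k=Q(z^{(k)})-Q(z^{(k-1)})-Q(w_k)$ satisfies $|C_k|\le2|z^{(k-1)}||w_k|$, so $\|C_k\|_{L^1}\le2\varepsilon_k$. Define
$$z'=z+\sum_kw_k,\qquad R'=R+\sum_k\big(S_k-C_k-\alpha_k^2Q(a_k)\big).$$
The sums are locally finite in time, and (4.2) shows that $(z',R')$ is a subsolution.

By (4.3) and (4.6), $\|R'\|_{L^1}\le5\eta/8$ and $\|z'-z\|_w\le\eta/8$. Moreover,
$$\|z'\|^2-\|z\|^2=\sum_k\big(\|w_k\|^2+2\langle z^{(k-1)},w_k\rangle\big)$$
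differs from $g$ by at most $5\eta/8$. Finally,
$$\|z'-z\|^2=\|z'\|^2-\|z\|^2-2\sum_k\langle z,w_k\rangle\le g+\tfrac78\eta.$$
This proves (2.13). $\square$

## 5. Local energy balance

This section treats the Euler equations on $\mathbb T^d$, and identifies $V$ with $\mathbb R^d$. It is needed only for Theorem 1.5.

A *state* is a smooth quadruple $(u,p,\mathsf R,Y)$ on $(0,\infty)\times\mathbb T^d$, with $\mathsf R$ symmetric and positive definite, such that
$$\partial_tu+\operatorname{div}(u\otimes u+\mathsf R)+\nabla p=0,\quad\operatorname{div}u=0,\quad\partial_tE+\operatorname{div}F=\tfrac12e',\quad\int E\,dx=\tfrac12e. \tag{5.1}$$
Here
$$E=\tfrac12\big(|u|^2+\operatorname{tr}\mathsf R\big),\qquad F=(E+p)u+\mathsf Ru+Y.$$
We measure its defect by
$$\mathfrak d=(\operatorname{tr}\mathsf R)^{3/2}+|Y|>0,\qquad\Theta(t)=\int\mathfrak d\,dx.$$

### 5.1. The initial state

**Lemma 5.1.** *Under the hypotheses of Proposition 2.9, there is a state with $\|u(t)-z(t)\|_w\le\frac\varepsilon2(t\wedge1)$.*

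*Proof.* Let $\sum_i\chi_i=1$ be a locally finite smooth partition of unity on $(0,\infty)$ with compact supports. Let $(u_i,M_i)$ be a space-time mollification of $(z,Q(z)+R)$ near $\operatorname{supp}\chi_i$.

The spatial mean of $z$ is constant in time. Hence the smooth field $g=\sum_i\chi_i'u_i=\sum_i\chi_i'(u_i-z)$ has zero mean. By (2.4),
$$u=\sum_i\chi_iu_i,\qquad\tilde R=\sum_i\chi_iM_i-2D\Delta^{-1}g-Q(u)$$
is a smooth subsolution. For small enough mollification scales, it satisfies the required bound and $\mathcal E(u,\tilde R)<e$.

Choose a smooth function $r>\gamma(\tilde R)$ with $\|u\|^2+\int r<e$, and add a positive function of time to $r$ to obtain equality. By (2.5), $\mathsf R=\tilde R+\frac rd\,\mathrm{Id}$ is positive definite. The momentum equation determines a smooth pressure. Finally, $\frac12e'-\partial_tE$ has zero mean, so the energy equation in (5.1) holds for a suitable smooth $Y$. $\square$

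### 5.2. Decay of the defect

Put $c=1/(200d)$.

**Lemma 5.2.** *Let $I$ be a compact interval contained in an open interval $J\Subset(0,\infty)$, and let $\varepsilon>0$. Every state can be modified within $J$ to a state $(u',p',\mathsf R',Y')$ such that*
$$\Theta'\le(1-8c)\Theta\ \text{ on }I,\qquad\Theta'\le(1+2c)\Theta\ \text{ on }J,$$
*and, at all times,*
$$\|u'-u\|_{L^3}^3\le C\,\Theta,\qquad\|u'-u\|_w+\|p'-p\|_{L^\infty}\le\varepsilon,$$
*where $C$ depends only on $d$.*

*Proof.*

**Step 1: Cells.** We use the staggered grid of [10]. Divide $\mathbb T^d$ into cubes of side $\ell$, with $1/\ell$ an even integer, colored as a checkerboard. Over black cubes use the time intervals $[j\ell,(j+1)\ell]$, and over white cubes shift these by $\ell/2$. Keep the cells which meet $I\times\mathbb T^d$. For small $\ell$, they lie in $J\times\mathbb T^d$.

In each cell, take a compactly supported smooth cutoff $0\le\alpha\le1$ which equals $1$ on the middle half of the time interval times the concentric cube of half the volume. At each $t\in I$, all cubes of one color are in the middle half of their time interval. Since $\mathfrak d$ is continuous and positive, for small $\ell$ we have
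$$\int\alpha^3\mathfrak d\,dx\ge\tfrac15\Theta\qquad\text{on }I. \tag{5.2}$$

**Step 2: Choice of a wave.** Evaluate $\mathsf R$, $r=\operatorname{tr}\mathsf R$ and $Y$ at the center of a cell. Choose $a$, and $h$ as in (4.1), as follows.

- If $|Y|\le r^{3/2}$, take $\theta=c^2$ and a fixed $h_1$ with $\int h_1^3=0$. Let $a$ be an eigenvector for the largest eigenvalue of $\mathsf R$, with $|a|^2$ equal to half that eigenvalue. Then $|a|^2\ge r/(2d)$.
- If $|Y|>r^{3/2}$, take a fixed $h_1$ with $\int h_1^3>0$, and define $a$ by $\frac12\overline{h^3}\,|a|^2a=Y$. Take $\theta\le c^2$ so small that $|a|^2$ is at most half the smallest eigenvalue of $\mathsf R$. One value of $\theta$ works on all of $\overline J\times\mathbb T^d$.

In both cases $a\otimes a\le\frac12\mathsf R$, $\overline{|h|}\le c$ and $\overline{|h|^3}\,|a|^3\le C\mathfrak d$. Also, for $0\le\alpha\le1$,
$$\big(r-\alpha^2|a|^2\big)^{3/2}+\Big|Y-\tfrac12\alpha^3\,\overline{h^3}\,|a|^2a\Big|\le\Big(1-\frac{\alpha^3}{4d}\Big)\mathfrak d. \tag{5.3}$$

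**Step 3: The momentum equation.** Let $u_c$ be the value of $u$ at the center of the cell, and let $\xi\perp a$ be a unit vector. Put
$$\phi=\lambda\xi\cdot(x-tu_c),\qquad D_c=\partial_t+u_c\cdot\nabla,$$
so that $D_c\phi=0$. Define $\Phi$, $w$ and $T$ by (4.4) with this phase. Below, $h$ stands for $h(\phi)$, and $\approx$ denotes equality up to a uniform error $O(\ell)+O_\ell(\lambda^{-1})$.

We have $D_cw=\operatorname{div}S_1$, where
$$S_1=\nabla D_c\Phi+(\nabla D_c\Phi)^T-2(\operatorname{div}D_c\Phi)\,\mathrm{Id}\approx0.$$
It follows that
$$\partial_tw+\operatorname{div}\big(u\otimes w+w\otimes u+w\otimes w-\alpha^2a\otimes a\big)=\operatorname{div}S,$$
where, by (4.5),
$$S=S_1+(u-u_c)\otimes w+w\otimes(u-u_c)+w\otimes w-\alpha^2a\otimes a-T\approx0.$$

Define
$$Z=\lambda^{-1}\Big[\alpha\,(u_c\cdot a)H'(\phi)+\tfrac12\alpha^2|a|^2G'(\phi)\Big]\xi,$$
so that $\operatorname{div}Z\approx\alpha h\,u\cdot a+\frac12\alpha^2(h^2-1)|a|^2$. Set
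$$u'=u+w,\qquad\mathsf R'=\mathsf R-\alpha^2a\otimes a-S+\pi\,\mathrm{Id},\qquad p'=p-\pi,$$
where the scalar $\pi$ is determined by the requirement $E'=E+\operatorname{div}Z$. Then $\pi$ is supported in the cell and $\pi\approx0$. The momentum equation holds, and $\int E'=\int E$. The matrix $\mathsf R'$ is positive definite once the errors are small.

**Step 4: The energy equation.** The function
$$g=\alpha(E+p)\,h+\alpha^2(u\cdot a)(h^2-1)+\tfrac12\alpha^3|a|^2\big(h^3-h-\overline{h^3}\big)$$
has zero mean in the fast variable $\phi$. Let $\tilde g$ be its primitive in $\phi$ with zero mean. Then $W=X_a(\lambda^{-1}\tilde g)$ is divergence free, supported in the cell, and $W\approx ga$.

Define
$$F'=F+u_c\operatorname{div}Z-D_cZ+W,\qquad Y'=F'-(E'+p')u'-\mathsf R'u'.$$
Since $\partial_t\operatorname{div}Z+\operatorname{div}(F'-F)=0$, the new quadruple is a state.

Expanding the products gives
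$$(E'+p')u'+\mathsf R'u'-(E+p)u-\mathsf Ru\approx u\operatorname{div}Z+ga+\tfrac12\alpha^3\,\overline{h^3}\,|a|^2a+\alpha h\,(\mathsf R-\alpha^2a\otimes a)a.$$
As $D_cZ\approx0$, we conclude that
$$Y'\approx Y-\tfrac12\alpha^3\,\overline{h^3}\,|a|^2a-\alpha h\,(\mathsf R-\alpha^2a\otimes a)a. \tag{5.4}$$

**Step 5: Estimates.** Carry out Steps 2–4 in every cell. The perturbations have disjoint supports. At the center of a cell, $|(\mathsf R-\alpha^2a\otimes a)a|\le r^{3/2}\le\mathfrak d$. Thus (5.3) and (5.4) give, in each cell,
$$\mathfrak d'\le\Big(1-\frac{\alpha^3}{4d}+|h(\phi)|\Big)\mathfrak d+O(\ell)+O_\ell(\lambda^{-1}).$$

Integrate in $x$, and take first $\ell$ small and then $\lambda$ large. Since $\overline{|h|}\le c$ and $\Theta$ is bounded below on $J$,
$$\Theta'\le(1+2c)\Theta-\frac1{4d}\int\alpha^3\mathfrak d\,dx.$$
Together with (5.2), this proves both bounds on $\Theta'$.

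The $L^3$ bound follows in the same way from $\overline{|h|^3}\,|a|^3\le C\mathfrak d$. Finally, $\pi\approx0$, and $\|w\|_w\to0$ uniformly in time as $\lambda\to\infty$. $\square$

*Proof of Proposition 2.9.* For $n\in\mathbb Z$, let $I_n=[4^n,4^{n+1}]$ and $J_n=(4^n/2,\,2\cdot4^{n+1})$. The intervals $J_n$ with $n$ of a fixed parity are disjoint.

Start from Lemma 5.1. Apply Lemma 5.2 for all even $n$, then for all odd $n$, and repeat. In the $j$-th round, $j\ge1$, use the tolerance $2^{-j-1}\varepsilon\inf_{J_n}(t\wedge1)$ on $J_n$.

Two consecutive rounds multiply $\Theta(t)$ by at most $(1-8c)(1+2c)<1$, for every $t>0$. Hence, locally uniformly in time, the velocities converge in $L^3$, the pressures converge in $L^\infty$, $\mathsf R\to0$ in $L^{3/2}$, and $Y\to0$ in $L^1$. We may pass to the limit in (5.1). Summing the tolerances gives the bound in $\|\cdot\|_w$. $\square$

## 6. Proof of main results

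### 6.1. The critical time and the energy channel

We first combine Propositions 2.7 and 2.8.

**Proposition 6.1.** *Let $y$, $b$, $e$ and $\varepsilon$ be as in Proposition 2.7, with $e$ bounded. There is a weak solution $z$ on $[0,\infty)$ with $z(0)=y(0)$, strongly continuous for $t>0$, such that*
$$\|z(t)\|^2=e(t),\qquad\|z(t)-y(t)\|_w\le2\varepsilon\,(t\wedge1)\qquad\text{for all }t>0.$$

*Proof.* Let $(z_1,R_1)$ be given by Proposition 2.7. Put $\sigma=e-\mathcal E(z_1,R_1)>0$, and for $q\ge1$ let
$$e_q=e-4^{-q}\sigma,\qquad\eta_q=\min\Big\{\frac{4^{-q}\sigma}{2(1+C_d)},\ 2^{-q}\varepsilon\,(t\wedge1)\Big\},$$
where $C_d$ is the constant in $\gamma(R)\le C_d|R|$.

Suppose $\mathcal E(z_q,R_q)<e_q$, as holds for $q=1$. Proposition 2.8 with $(e_q,\eta_q)$ gives $(z_{q+1},R_{q+1})$, and
$$\mathcal E(z_{q+1},R_{q+1})\le e_q+(1+C_d)\eta_q<e_{q+1}.$$
So the iteration continues for all $q$. By (2.13),
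$$\|z_{q+2}-z_{q+1}\|^2\le e_{q+1}-e_q+\eta_q+\eta_{q+1}\le2\cdot4^{-q}\sigma.$$

Thus $z_q\to z$ in $\mathcal H$ and $R_q\to0$ in $L^1$, locally uniformly on $(0,\infty)$. The limit is a weak solution on $(0,\infty)$ with energy $e$, and satisfies the stated bound in $\|\cdot\|_w$.

Since $e$ is bounded, that bound implies $z(t)\rightharpoonup y(0)$ as $t\to0^+$. Setting $z(0)=y(0)$ and letting $s\to0^+$ in (2.3) completes the proof. $\square$

*Proof of Theorem 1.4.* Part (i) is Lemma 2.4.

For (ii), take $y$ and $\underline e$ from Proposition 2.5, and apply Proposition 6.1 on $[T_*,\infty)$ with $b=\underline e$. On $[0,T_*]$, the function $y$ is a weak solution, by Lemma 2.4 and weak continuity. Concatenating the two solutions proves (ii).

Part (iii) is trivial if $T_*=\infty$. Otherwise, let $\tilde y\in\mathcal A(z_0)$ and $0<\theta<1$. The relaxed solution $y_\theta=(1-\theta)\tilde y+\theta y$ belongs to $\mathcal A(z_0)$, and $\|y_\theta-\tilde y\|\le2\theta\sqrt{E_0}$. On $[T_*,\infty)$ it has the budget
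$$e_\theta=(1-\theta)E_0+\theta\,\underline e, \tag{6.1}$$
which is strictly less than $E_0$ for $t>T_*$. Apply Proposition 6.1 to $y_\theta$ with $e\equiv E_0$, and concatenate as before. The resulting solution stays within $2\varepsilon+2\theta\sqrt{E_0}$ of $\tilde y$ in $\|\cdot\|_w$ at all times. Since $\varepsilon$ and $\theta$ are arbitrary, (iii) follows. $\square$

*Proof of Theorem 1.5.* In the proof of Proposition 6.1, replace the iteration by one application of Proposition 2.9 to $(z_1,R_1)$. The proof of Theorem 1.4 is otherwise unchanged. $\square$

### 6.2. Dissipative solutions for all $L^2$ data

*Proof of Theorems 1.2 and 1.3.*

**Local existence.** Every datum $z_0$ has a weak solution of constant energy on some interval $[0,T)$ with $T>0$. If $T_*>0$, take $z_*$. If $T_*=0$, apply Theorem 1.4(ii) with $e\equiv E_0$.

**Global existence.** Consider all weak solutions with datum $z_0$ and non-increasing energy, defined on intervals $[0,T)$ with $0<T\le\infty$. Order them by extension. The union of a chain is again such a solution, so Zorn's lemma gives a maximal one, $z$.

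Suppose its endpoint $T$ is finite. By (2.10), $z(t)$ has a weak limit $z(T)$ as $t\to T^-$, and
$$\|z(T)\|\le\inf_{t<T}\|z(t)\|.$$
Local existence from $z(T)$ then extends $z$ with non-increasing energy. This contradicts maximality, so $T=\infty$.

**The dichotomy.** Let $z$ be a dissipative solution. Suppose first that $T_*(z(t_0))=0$ for some $t_0\ge0$. Apply Theorem 1.4(ii) to the datum $z(t_0)$ with the profiles (6.1), $0<\theta<1$. Concatenating with $z|_{[0,t_0]}$ gives a continuum of dissipative solutions with distinct energies.

Suppose instead that $T_*(z(t_0))>0$ for all $t_0\ge0$. Since $z(t_0+\cdot)\in\mathcal A(z(t_0))$, Theorem 1.4(i) shows that the energy of $z$ is constant on a right neighborhood of each $t_0$.

In this case, let $z'$ be any dissipative solution with the same datum, and let $t_0$ be the supremum of the times up to which $z$ and $z'$ agree. If $t_0<\infty$, they agree at $t_0$ by weak continuity. Both translates then lie in $\mathcal A(z(t_0))$, so they agree on $[t_0,\,t_0+T_*(z(t_0)))$, a contradiction. Hence $z'=z$. $\square$

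## 7. Appendix

*Proof of Lemma 3.1.* We first represent the stress by a measure. We then smooth it locally, in the manner of Meyers and Serrin [24], and correct the resulting error in the equation.

**Step 1: A measure.** The map
$$D\varphi\mapsto\langle v,\varphi\rangle-\int D\varphi:N$$
is well defined on $D\mathscr V\subset C_0(\Omega;\mathbb M)$, as one sees by applying the hypothesis to $\pm\varphi$. It is dominated by the sublinear functional $A\mapsto m\sup_x\kappa(A(x))\le m\|A\|_{L^\infty}$.

The Hahn–Banach and Riesz theorems give a finite $\mathbb M$-valued measure $\mu$ such that, with $M=N+\mu$,
$$\langle v,\varphi\rangle=\int D\varphi:dM\quad(\varphi\in\mathscr V),\qquad\int A:d\mu\le m\quad(A\in C_c(\Omega;K)). \tag{7.1}$$

**Step 2: Localization.** Take a partition of unity $\zeta_j\in C_c^\infty(B_j)$, $\zeta_j\ge0$, where the doubled balls $2B_j\Subset\Omega$ are locally finite. By (7.1) and de Rham's theorem, there are distributions $\pi^\pm$ on $2B_j$ with
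$$v^++\operatorname{div}M=\nabla\pi^+,\qquad v^-+\operatorname{div}M^T=\nabla\pi^-.$$
In the Euler case we take $\pi^+=\pi^-$. Up to gradients, the divergences of $\zeta_jM$ and $\zeta_jM^T$ are then the two components of
$$G_j=\big(M\nabla\zeta_j-\zeta_jv^+-\pi^+\nabla\zeta_j,\ \ M^T\nabla\zeta_j-\zeta_jv^--\pi^-\nabla\zeta_j\big).$$

Let $\mathcal N$ be the fundamental solution of $\Delta$. Since $\Delta\pi^\pm=\partial_k\partial_lM_{kl}$, each $\pi^\pm$ differs from $\partial_k\partial_l\mathcal N*(\mathbf 1_{2B_j}M_{kl})$ by a harmonic function on $2B_j$. The Schauder estimate $\|\nabla^2\mathcal N*g\|_{L^\infty}\le C_j\|g\|_{C^{1/2}}$ for $g\in C_c^\infty(B_j)$ therefore yields
$$|\langle G_j,g\rangle|\le C_j\|g\|_{C^{1/2}}\qquad\text{for all smooth }g. \tag{7.2}$$

**Step 3: The corrector.** Let $\rho_\epsilon\ge0$ be a radial mollifier supported in $\{|x|\le\epsilon\}$, and let $k_\epsilon=\mathcal N-\rho_\epsilon*\mathcal N$. By the mean value property, $k_\epsilon$ is supported in the same ball.

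We have $|\nabla^lk_1(x)|\le C|x|^{2-d-l}$ for $l=1,2$. Scaling gives
$$\|\nabla k_\epsilon\|_{L^1}\le C\epsilon,\qquad\|\nabla k_\epsilon(\cdot+x)-\nabla k_\epsilon\|_{L^1}\le C\epsilon^{1/2}|x|^{1/2}.$$
Hence $\|\nabla k_\epsilon*g\|_{C^{1/2}}\le C\epsilon^{1/2}\|g\|_{L^\infty}$ for $\epsilon\le1$.

Put $\Phi_{j,\epsilon}=k_\epsilon*G_j$. By (7.2) and duality, $\nabla\Phi_{j,\epsilon}$ is a measure of mass at most $C_j\epsilon^{1/2}$. It is the limit in total variation of the smooth functions $\nabla(k_\epsilon-k_{\epsilon'})*G_j$ as $\epsilon'\to0$, so it belongs to $L^1$.

Since $\Delta\Phi_{j,\epsilon}=G_j-\rho_\epsilon*G_j$, identity (2.4) gives
$$\int D\varphi:\zeta_j\,dM=\int D\varphi:\big(\rho_\epsilon*(\zeta_jM)+2D\Phi_{j,\epsilon}\big)\qquad(\varphi\in\mathscr V). \tag{7.3}$$

**Step 4: Conclusion.** Choose $\epsilon_j$ smaller than the radius of $B_j$, and so small that
$$R^{(2)}=\sum_j\Big[\rho_{\epsilon_j}*(\zeta_jN)-\zeta_jN+2(D\Phi_{j,\epsilon_j})^\circ\Big]$$
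satisfies $C_d\|R^{(2)}\|_{L^1}\le\delta$. Set
$$R^{(1)}=\sum_j\rho_{\epsilon_j}*(\zeta_j\mu)\in L^1,\qquad R=R^{(1)}+R^{(2)}.$$
Summing (7.3) over $j$ and using (7.1) gives $\langle v,\varphi\rangle=\int D\varphi:(N+R)$.

Let $A\in C_c(\Omega;K)$. The field $\sum_j\zeta_j\,\rho_{\epsilon_j}*A$ also belongs to $C_c(\Omega;K)$, because $K$ is convex and contains $0$. Hence $\int A:R^{(1)}\le m$ by (7.1). By (2.6) and approximation of $R^{(1)}$ by step functions, the supremum of the left side over $A$ equals $\int\gamma(R^{(1)})$. Therefore
$$\int\gamma(R)\le\int\gamma(R^{(1)})+C_d\|R^{(2)}\|_{L^1}\le m+\delta.\qquad\square$$
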